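\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bbr{\mathbb{R}}
\def\bbz{\mathbb{Z}}
\def\bbt{\mathbb{T}}
\def\ccal{\mathcal{C}}
\def\wcal{\mathcal{W}}
\def\tcal{\mathcal{T}}
\def\vare{\varepsilon}
\def\Bad{\mathrm{Bad}}
\def\Cov{\mathrm{Cov}}
\def\Ad{\mathrm{Ad}}
\def\diag{\mathrm{diag}}

\title[Gallagher's theorem for badly approximable pairs]{\sc Gallagher's Theorem for Badly Approximable Pairs and for Product Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Gallagher's zero-one law for pairs of numbers with partial quotients at most $N$, for every $N\geq3$. We also prove Khintchine's theorem for arbitrary products of two or more Frostman measures of exponent close to one.
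\end{abstract}

\section{Introduction}\label{sec;intro}

Let $\bbt=\bbr/\bbz$ and let $\|y\|$ be the distance from $y$ to the nearest integer. Let $d\geq2$ and let $\psi:[1,\infty)\to(0,\infty)$ be non-increasing. Define
\begin{align*}
\wcal(\psi)&=\{y\in\bbt^d:\ \max_i\|qy_i\|^d<\psi(q)\ \mbox{for infinitely many } q\geq1\},\\
\wcal^\times(\psi)&=\{y\in\bbt^d:\ \textstyle\prod_i\|qy_i\|<\psi(q)\ \mbox{for infinitely many } q\geq1\}.
\end{align*}
By the theorems of Khintchine and Gallagher~\cite{Ga}, these sets have Lebesgue measure zero or one according as $\sum\psi(q)$, respectively $\sum\psi(q)(\log q)^{d-1}$, converges or diverges. Let $\Bad=\{y\in\bbt:\inf_{q\geq1}q\|qy\|>0\}$. A probability measure $\mu$ on $\bbt$ is \emph{$s$-Frostman} if $\mu(I)\ll|I|^s$ for all intervals $I$. It has \emph{polynomial decay} if $|\hat\mu(q)|\ll|q|^{-\omega}$ for some $\omega>0$ and all integers $q\neq0$. Our results are the following.

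\begin{thm}\label{bad-pairs}
Let $d=2$.
\begin{itemize}
\item[(i)] Let $\alpha\in\Bad$ and let $\mu$ have polynomial decay. If $\sum\psi(q)\log q=\infty$, then $(\alpha,\beta)\in\wcal^\times(\psi)$ for $\mu$-almost every $\beta$.
\item[(ii)] Let $\mu_1,\mu_2$ be $s$-Frostman with $s>2/3$, and suppose $\mu_1(\Bad)=\mu_2(\Bad)=1$. If $\sum\psi(q)\log q<\infty$, then $(\mu_1\times\mu_2)(\wcal^\times(\psi))=0$.
\end{itemize}
\end{thm}

\begin{thm}\label{products}
For every $d\geq2$ there is $\delta>0$ with the following property. Let $\nu=\mu_1\times\cdots\times\mu_d$, where each $\mu_i$ is $s$-Frostman.
\begin{itemize}
\item[(i)] Suppose $s\geq1-\delta$. If $\sum\psi(q)=\infty$, then $\nu(\wcal(\psi))=1$. If $\sum\psi(q)(\log q)^{d-1}=\infty$, then $\nu(\wcal^\times(\psi))=1$.
\item[(ii)] Suppose $s>d/(d+1)$. If $\sum\psi(q)<\infty$, then $\nu(\wcal(\psi))=0$. This assertion is false for every $s<d/(d+1)$.
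\end{itemize}
\end{thm}

Theorem~\ref{bad-pairs} implies that Gallagher's law holds, with the same series, for Hausdorff measure on the pairs with partial quotients at most $N$, whenever $N\geq3$. The precise statement is Corollary~\ref{gallagher-FN} at the end of the paper.

Littlewood's conjecture asserts that $\liminf q\|q\alpha\|\|q\beta\|=0$ for all $\alpha,\beta$. It is trivial outside $\Bad\times\Bad$, and its exceptional set has dimension zero~\cite{EKL}. Since $\Bad$ is Lebesgue null, neither Gallagher's theorem nor its fibred versions~\cite{BHV,CYa} give the rate for a typical pair in $\Bad\times\Bad$. Pollington and Velani~\cite{PV} replaced Lebesgue measure by Kaufman's measures on $\Bad$, which have polynomial decay~\cite{Ka}, and obtained $q\|q\alpha\|\|q\beta\|\leq1/\log q$ infinitely often. The refinements known to us, such as~\cite{PVZZ,CT}, use a lacunary sequence of denominators and do not go beyond the first power of $\log q$. To our knowledge it has remained open whether Gallagher's second logarithm can be recovered. Theorem~\ref{bad-pairs}(i) recovers it for every $\alpha\in\Bad$, and part (ii) shows that the resulting rate is optimal.

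Theorem~\ref{products} concerns the question of Kleinbock, Lindenstrauss and Weiss~\cite[Section 10]{KLW} on Khintchine's theorem for fractal measures. After the work of Khalil and Luethi~\cite{KL}, the self-similar case was settled by B\'enard, He and Zhang~\cite{BHZ1,BHZ2}; see~\cite{AG,Sh,Zh} for recent extensions. Datta and Jana~\cite{DJ} and Chow and Yu~\cite{CYu} work with measures of large Fourier $\ell^1$-dimension, and the latter paper also treats multiplicative approximation on products of missing-digit sets. Theorem~\ref{products} assumes neither self-similarity nor an $\ell^1$ bound. Independence of the coordinates is essential, since the badly approximable vectors have full dimension in $\bbt^d$. For the same reason the theorem fails for $d=1$. We do not determine the best $\delta$ in (i), nor do we prove a convergence statement on each individual fibre in Theorem~\ref{bad-pairs}.

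Our starting point is the argument by which Mohammadi~\cite[Section 4]{Mo} classifies horospherical invariant measures. Invariance lets one insert a short horospherical average, non-divergence puts most starting points in a compact set, and mixing handles the short average after thickening. The thickening goes back to Margulis' thesis; see also~\cite{KM1,KM3}. Our measures have no invariance, so the work consists in reaching one that does. For product measures we use the Cauchy--Schwarz inequality on short intervals, as for the Gowers box norm. On a fibre we factor the diagonal element through $\mathrm{SL}_2(\bbr)\ltimes\bbr^2$, as Chow and Yang~\cite{CYa} do for lines, and compare $\mu$ with Haar measure on a closed horosphere. The short averages of Lemma~\ref{short-average} are a device of Venkatesh~\cite{Ve}. The separate treatment of near and distant times appears in~\cite{BG,KL,BHZ1}, and the final Borel--Cantelli argument follows~\cite{KM2}.

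\section{Notation and Preliminaries}\label{sec;notation}

Let $G=\mathrm{SL}_{d+1}(\bbr)$, let $X=G/\mathrm{SL}_{d+1}(\bbz)$ be the space of unimodular lattices, and let $m$ be its invariant probability measure. Let $\lambda(x)$ be the least supremum norm of a nonzero vector of $x\in X$. For $t,y\in\bbr^d$ put
$$a_t=\diag(e^{t_1},\ldots,e^{t_d},e^{-\sum t_i}),\qquad u(y)=\begin{pmatrix}I_d&y\\0&1\end{pmatrix},\qquad x_t(y)=a_tu(y)\bbz^{d+1}.$$
Thus $x_t$ is a map from $\bbt^d$ to $X$. We write $|t|=\sum|t_i|$ and $\sigma(\phi)=\int\phi\,d\sigma$.

Test functions on $X$ are real and smooth with bounded derivatives. They need not have compact support. Let $S(\phi)$, respectively $S_2(\phi)$, be the largest supremum norm, respectively $L^2(m)$-norm, of the derivatives of $\phi$ of order at most $k$ along a fixed basis of $\mathrm{Lie}(G)$. Then $S_2\leq S$, and
\begin{gather*}
S(\phi\phi')\ll S(\phi)S(\phi'),\qquad S(\phi\circ g)\ll\|\Ad g\|^kS(\phi),\\
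|\phi(\exp(Z)x)-\phi(x)|\ll\|Z\|S(\phi).
\end{gather*}
The order $k$ and the exponents $\gamma,\gamma_0,\gamma_1,\ldots\in(0,1/2]$ depend only on $d$. Implied constants may also depend on the given measures and on $\alpha$. We fix $k\geq4$ so that the following holds.

\begin{thm}[Exponential mixing, {\cite[Section 3]{KM2}}]\label{mixing}
For all $g\in G$,
$$|m((\phi\circ g)\phi')-m(\phi)m(\phi')|\ll\|g\|^{-\gamma}S_2(\phi)S_2(\phi').$$
\end{thm}

We fix $\gamma_0$ with $\|a_t\|^{-\gamma}\leq e^{-\gamma_0|t|}$ for all $t$. The next proposition is a quantitative real version of the argument from~\cite{Mo} described above.

\begin{prop}\label{thickening}
Let $b_\tau=\exp(\tau B)$, where $B$ is a traceless diagonal matrix with exactly two eigenvalues. Let $W=\{g:b_{-\tau}gb_\tau\to e\mbox{ as }\tau\to\infty\}$. Let $\sigma$ be a $W$-invariant probability measure on $X$ with $\sigma\{\lambda<\vare\}\leq C\vare$ for all $\vare>0$. Then for $\tau\geq0$,
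$$|\sigma(\phi\circ b_\tau)-m(\phi)|\ll_{B,C}e^{-\gamma_1\tau}S(\phi),$$
where $\gamma_1>0$ depends only on $B$.
\end{prop}

\begin{proof}
Assume $S(\phi)\leq1$. Let $P$ be the parabolic subgroup whose Lie algebra is not expanded by $b_\tau$. In the coordinates $g=pw$, Haar measure on $G$ is the product of left Haar measure on $P$ and Haar measure on $W$.

Let $0<\vare\leq1$ and $\rho=c\vare^{d+1}$ with $c$ small. Choose smooth functions $f_P,f_W\geq0$ of integral one, supported in the $\rho$-balls of $P$ and $W$, whose derivatives up to order $k$ are $\rho^{-O(1)}$. If $\lambda(x)\geq\vare$, then $x$ has a basis of vectors of norm $O(\vare^{-d})$, so the injectivity radius at $x$ is $\gg\vare^{d+1}$. Hence $F_x(pwx)=f_P(p)f_W(w)$ defines a function on $X$ with $m(F_x)=1$ and $S_2(F_x)\leq\rho^{-O(1)}$. For $p$ in the support of $f_P$, the element $b_\tau pb_{-\tau}$ is within $O(\rho)$ of the identity. Therefore
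\begin{align*}
\int_Wf_W(w)\phi(b_\tau wx)\,dw&=m((\phi\circ b_\tau)F_x)+O(\rho)\\
&=m(\phi)+O(\rho+\rho^{-O(1)}\|b_\tau\|^{-\gamma}).
\end{align*}
By invariance, the $\sigma$-integral of the left side over $X$ is $\sigma(\phi\circ b_\tau)$. The points with $\lambda(x)<\vare$ contribute $O(C\vare)$. Now take $\vare=e^{-\gamma_1\tau}$ with $\gamma_1$ small.
\end{proof}

Only two matrices $B$ will occur, and we use the same $\gamma_1$ for both. Let
$$\ccal_0=\{t\in\bbr^d:\ \min_it_i\geq|t|/(2d)\}.$$
The following is a case of the main result of~\cite{KM3}.

\begin{cor}\label{torus}
For $t\in\ccal_0$ we have $\left|\int_{\bbt^d}\phi(x_t(y))\,dy-m(\phi)\right|\ll e^{-\gamma_2|t|}S(\phi)$.
\end{cor}

\begin{proof}
Put $\tau=\min t_i$, $b_\tau=a_{(\tau,\ldots,\tau)}$ and $v=t-(\tau,\ldots,\tau)$. Then $W=u(\bbr^d)$, and the image $\sigma$ of Lebesgue measure under $x_v$ is $W$-invariant. Let $\vare\leq1$. Since all $v_i\geq0$, the inequality $\lambda(x_v(y))<\vare$ gives an integer $1\leq q<\vare e^{|v|}$ with $\|qy_i\|<\vare e^{-v_i}$ for all $i$. Hence $\sigma\{\lambda<\vare\}\leq2^d\vare^{d+1}$, and Proposition~\ref{thickening} applies.
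\end{proof}

Given a subgroup $n(h)=I+hE_{ij}$ with $i\neq j$, put $A_H\phi=\frac1H\int_0^H\phi\circ n(h)\,dh$.

\begin{lem}\label{short-average}
Let $\sigma$ be a probability measure on $X$ such that $|\sigma(\phi)-m(\phi)|\leq E\,S(\phi)$ for all $\phi$. If $m(\phi)=0$ and $H\geq1$, then
$$\sigma(|A_H\phi|)\ll(H^{-\gamma/2}+H^{2k}E^{1/2})S(\phi).$$
\end{lem}

\begin{proof}
Assume $S(\phi)\leq1$. Expanding the square and using Theorem~\ref{mixing} gives $m((A_H\phi)^2)\ll H^{-\gamma}$. Also $S((A_H\phi)^2)\ll H^{4k}$. So $\sigma((A_H\phi)^2)\ll H^{-\gamma}+H^{4k}E$.
\end{proof}

Let $\ccal\subset[0,\infty)^d$ be a closed convex cone with nonempty interior. For $t,t'\in\ccal$ we always write $M=\max(|t|,|t'|)$. We call a probability measure $\nu$ on $\bbt^d$ \emph{good on $\ccal$} if there is $\kappa>0$ such that for all $t,t'\in\ccal$ and all $\phi,\phi'$,
\begin{align}
|\nu(\phi\circ x_t)-m(\phi)|&\ll e^{-\kappa|t|}S(\phi),\label{e;single}\\
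|\Cov_\nu(\phi\circ x_t,\phi'\circ x_{t'})|&\ll e^{-\gamma_0|t-t'|}S_2(\phi)S_2(\phi')+e^{-\kappa M}S(\phi)S(\phi').\label{e;double}
\end{align}

\begin{lem}\label{near}
Suppose \eqref{e;single} holds with $\kappa=\kappa_0$, and put $\vare_0=\min(\frac12,\frac{\kappa_0}{4k})$. Then \eqref{e;double} holds with $\kappa=\kappa_0/2$ whenever $|t-t'|\leq\vare_0M$.
\end{lem}

\begin{proof}
We may assume $|t|=M$, so that $|t'|\geq M/2$. We have $(\phi\circ x_t)(\phi'\circ x_{t'})=\Phi\circ x_t$, where $\Phi=\phi\cdot(\phi'\circ a_{t'-t})$ satisfies $S(\Phi)\ll e^{2k\vare_0M}S(\phi)S(\phi')$. Apply \eqref{e;single} to $\Phi$, $\phi$ and $\phi'$, and then apply Theorem~\ref{mixing}.
\end{proof}

\section{Expanding translates of product measures}\label{sec;product}

The aim of this section is the following theorem.

\begin{thm}\label{product-good}
There is $\delta=\delta(d)>0$ such that every product $\nu=\mu_1\times\cdots\times\mu_d$ of $(1-\delta)$-Frostman measures is good on $\ccal_0$.
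\end{thm}

Let $t\in\ccal_0$. Put $N_j=N_j(t)=e^{t_j+|t|}$ and $N=e^{2|t|}$, so that $e^{|t|}\leq N_j\leq N$. If $e_j$ is the $j$th basis vector, then
\begin{equation}\label{e;shift}
x_t(y+he_j/N_j)=u(he_j)x_t(y).
\end{equation}
Fix an index $i$. We write points of $\bbt^d$ as $(y,z)$, where $y\in\bbt$ is the $i$th coordinate and $z\in\bbt^{d-1}$. Accordingly $\nu=\mu_i\times\nu'$. The first lemma says that most slices equidistribute. This is where $d\geq2$ is used.

\begin{lem}\label{slices}
We have $\displaystyle\int_\bbt\left|\int_{\bbt^{d-1}}\Phi(x_t(y,z))\,dz-m(\Phi)\right|dy\ll e^{-\gamma_3|t|}S(\Phi)$.
\end{lem}

\begin{proof}
We may assume $m(\Phi)=0$. Choose $j\neq i$ and let $A_H$ be the average along $u(he_j)$. By \eqref{e;shift}, replacing $\Phi$ by $A_H\Phi$ does not change the inner integral. So the left side is at most $\int_{\bbt^d}|A_H\Phi|\circ x_t$. Apply Corollary~\ref{torus} and Lemma~\ref{short-average} with $H=e^{\gamma_2|t|/(8k)}$.
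\end{proof}

Let $\sigma$ be a product of $p$ measures which are $(1-\delta)$-Frostman. If $f\geq0$ is $L$-Lipschitz on $\bbt^p$ and $0<\rho\leq1$, then
\begin{equation}\label{e;frostman}
\sigma(f)\ll L\rho+\rho^{-p\delta}\int_{\bbt^p}f.
\end{equation}
To see this, replace $f$ at each point by its mean over the cube of side $\rho$ centred there, and use Fubini's theorem.

\begin{prop}\label{bilinear}
Let $\gamma_4=\gamma_3/(4k)$ and $1\leq H\leq e^{\gamma_4|t|}$. Let $m(\phi)=0$ and $S(\phi)\leq1$. Let $w:\bbt^d\to[-1,1]$ be a Borel function which is $L$-Lipschitz in the $i$th coordinate. If all $\mu_j$ are $(1-\delta)$-Frostman, then
$$|\nu(w\cdot(\phi\circ x_t))|\ll LH/N_i+e^{6d\delta|t|}H^{-\gamma/2}.$$
\end{prop}

\begin{proof}
Put $F=\phi\circ x_t$, $J=\lceil N_i/H\rceil$ and $\rho=N^{-3}$. The function $F$ is $O(N)$-Lipschitz by \eqref{e;shift}. Divide $\bbt$ into $J$ half-open intervals $I$ of length $1/J$, and put
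$$F_I(z)=\int_IF(y,z)\,d\mu_i(y).$$
For fixed $z$, the function $w$ varies by at most $L/J$ on each $I$. Also $F_I$ is $O(N\mu_i(I))$-Lipschitz. So \eqref{e;frostman} gives
\begin{equation}\label{e;first}
|\nu(wF)|\leq\frac LJ+\sum_I\nu'(|F_I|)\ll\frac{LH}{N_i}+N^{-2}+\rho^{-(d-1)\delta}\sum_I\int|F_I(z)|\,dz.
\end{equation}

Let $R(y,y')=\int F(y,z)F(y',z)\,dz$. Let $f(y,y')=|R(y,y')|\max(0,2-J\|y-y'\|)$. Since $J\leq2N_i/H\leq2N$, the function $f$ is $O(N)$-Lipschitz. By the Cauchy--Schwarz inequality and \eqref{e;frostman},
\begin{align*}
\Big(\sum_I\int|F_I|\,dz\Big)^2&\leq J\sum_I\iint_{I\times I}R\,d\mu_id\mu_i\leq J\,(\mu_i\times\mu_i)(f)\\
&\ll N^{-1}+\rho^{-2\delta}\frac1H\int_{-2H}^{2H}\int_\bbt|R(y,y+h/N_i)|\,dy\,dh.
\end{align*}
By \eqref{e;shift} we have $R(y,y+h/N_i)=\int\Phi_h(x_t(y,z))\,dz$, where $\Phi_h=\phi\cdot(\phi\circ u(he_i))$. For $|h|\leq2H$ we have $S(\Phi_h)\ll H^{2k}$, and Theorem~\ref{mixing} gives $|m(\Phi_h)|\ll(1+|h|)^{-\gamma}$. Lemma~\ref{slices} now shows that the last display is
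$$\ll N^{-1}+\rho^{-2\delta}(H^{-\gamma}+H^{2k}e^{-\gamma_3|t|})\ll\rho^{-2\delta}H^{-\gamma}.$$
Substituting in \eqref{e;first} finishes the proof, because $\rho^{-d\delta}=e^{6d\delta|t|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{product-good}]
Put $\kappa_0=\gamma\gamma_4/4$, let $\vare_0$ be as in Lemma~\ref{near}, and put
$$\vare_1=\frac{\vare_0}{2d},\qquad\delta=\frac{\kappa_0\vare_1}{12d}.$$
Proposition~\ref{bilinear} with $w=1$ and $H=e^{\gamma_4|t|}$ gives \eqref{e;single} with $\kappa=\kappa_0$.

By Lemma~\ref{near} it remains to consider $|t-t'|>\vare_0M$. Every $v\in\bbr^d$ satisfies $|v|\leq2d\max_i|v_i+\sum_jv_j|$. So, after exchanging $t$ and $t'$ if necessary, there is an $i$ with
$$N_i(t)\geq e^{\vare_1M}N_i(t').$$
In particular $|t|\geq\vare_1M/2$. We may assume $m(\phi)=0$ and $S(\phi),S(\phi')\leq1$. Apply Proposition~\ref{bilinear} with $w=\phi'\circ x_{t'}$, $L\ll N_i(t')$ and $H=e^{\gamma_4\vare_1M/2}$. We get
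$$|\nu((\phi'\circ x_{t'})(\phi\circ x_t))|\ll e^{-\vare_1M/2}+e^{6d\delta M-\kappa_0\vare_1M}\ll e^{-\kappa_0\vare_1M/2}.$$
By \eqref{e;single} the same bound holds for $\nu(\phi\circ x_t)$, and \eqref{e;double} follows.
\end{proof}

\section{Expanding translates on a badly approximable fibre}\label{sec;fibre}

In this section $d=2$. We fix $\alpha$ and $0<c\leq1$ with $q\|q\alpha\|\geq c$ for all $q\geq1$. We also fix $\mu$ with $|\hat\mu(q)|\ll|q|^{-\omega}$, where $0<\omega\leq1$. Put $\theta=\omega/20$ and $\eta=\theta/50$.

For $t\in\bbr^2$ let $r=t_1+t_2/2$ and $\tau=t_2$. Then
$$a_t=b_\tau c_r,\qquad b_\tau=\diag(e^{-\tau/2},e^\tau,e^{-\tau/2}),\qquad c_r=\diag(e^r,1,e^{-r}).$$
Let $\ccal_1=\{t:\eta r/2\leq\tau\leq\eta r\}$. On this cone $r\leq|t|\leq2r$.

\begin{thm}\label{fibre-good}
The measure $\delta_\alpha\times\mu$ is good on $\ccal_1$.
\end{thm}

We first describe the closed horospheres with which $\mu$ will be compared. The group expanded by $b_\tau$ is
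$$W=\{v(\xi)=I+\xi_1E_{21}+\xi_2E_{23}:\ \xi\in\bbr^2\}.$$
Put $y_r=c_ru(\alpha,0)\bbz^3$ and
$$\Lambda_r=\{(e^r(p+q\alpha),e^{-r}q):\ p,q\in\bbz\}.$$
The lattice $y_r$ is the sum of $\bbz e_2$ and a copy of $\Lambda_r$ in the first and third coordinates. For $r\geq0$, nonzero vectors of $\Lambda_r$ have supremum norm at least $\sqrt c$. Hence $Wy_r\cong\bbr^2/\Lambda_r^*$ is a compact orbit on which $\lambda\geq\sqrt c$.

Put $P_t(\xi)=b_\tau v(\xi)y_r$, and let $\sigma_t$ be the image under $P_t$ of the Haar probability measure on $\bbr^2/\Lambda_r^*$. Then $x_t(\alpha,\beta)=P_t(0,e^r\beta)$, and Proposition~\ref{thickening} gives
\begin{equation}\label{e;horosphere}
|\sigma_t(\phi)-m(\phi)|\ll e^{-\gamma_1\tau}S(\phi).
\end{equation}

Write $e(y)=e^{2\pi iy}$. A $C^4$ function $F$ on $\bbr^2/\Lambda_r^*$ has a Fourier series indexed by $\zeta\in\Lambda_r$. If $q(\zeta)$ is the integer $q$ in the definition of $\zeta$, then
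\begin{equation}\label{e;fourier}
F(0,e^r\beta)=\sum_{\zeta\in\Lambda_r}\hat F(\zeta)e(q(\zeta)\beta),\qquad|\hat F(\zeta)|\ll\|F\|_{C^4}(1+|\zeta|)^{-4}.
\end{equation}
Since $\Lambda_r$ is uniformly discrete, the coefficients have absolute sum $O(\|F\|_{C^4})$, and those with $|\zeta|>R$ have absolute sum $O(\|F\|_{C^4}R^{-2})$.

\begin{lem}\label{transfer}
Let $r>0$ and $1\leq R\leq e^{r/2}$, and let $q'$ be an integer with $|q'|\leq ce^r/(2R)$. Then
$$\left|\int\big(F(0,e^r\beta)-\hat F(0)\big)e(q'\beta)\,d\mu(\beta)\right|\ll\|F\|_{C^4}(e^{-\omega r/2}+R^{-2}).$$
\end{lem}

\begin{proof}
If $0<|\zeta|\leq R$, then $|p+q\alpha|\leq Re^{-r}<1$. So $q\neq0$, and the assumption on $\alpha$ gives $|q|\geq ce^r/R$. Therefore $|q+q'|\geq ce^{r/2}/2$. Now use \eqref{e;fourier} and the decay of $\hat\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibre-good}]
Assume $S(\phi),S(\phi')\leq1$. The function $F=\phi\circ P_t$ satisfies $\|F\|_{C^4}\ll e^{6\tau}\leq e^{6\eta r}$ and $\hat F(0)=\sigma_t(\phi)$. Lemma~\ref{transfer} with $q'=0$ and $R=e^{r/2}$, together with \eqref{e;horosphere}, gives \eqref{e;single}.

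Let $\vare_0$ be given by Lemma~\ref{near}, and let $t,t'\in\ccal_1$ satisfy $|t-t'|>\vare_0M$. Denote their coordinates by $(r,\tau)$ and $(r',\tau')$. We may assume that $r'\leq r$ and that $r$ is large. Then $r\leq M\leq2r$, so it suffices to bound the covariance by $O(e^{-\kappa r})$ for some $\kappa>0$.

\textit{Case 1: $r-r'\geq\theta r$.} Put $R=e^{\theta r/4}$. Expand $\phi'(x_{t'}(\alpha,\beta))$ by \eqref{e;fourier} and discard the terms with $|\zeta|>R$. The error is $O(e^{6\eta r}R^{-2})$. The remaining frequencies satisfy $|q'|\leq Re^{r'}\leq ce^r/(2R)$. Applying Lemma~\ref{transfer} to each of them gives
$$\left|\int\big(\phi(x_t(\alpha,\beta))-\sigma_t(\phi)\big)\phi'(x_{t'}(\alpha,\beta))\,d\mu(\beta)\right|\ll e^{12\eta r-\theta r/2}\leq e^{-\theta r/4}.$$
The same bound holds with $\phi'=1$, and hence it holds for the covariance.

\textit{Case 2: $r-r'<\theta r$.} We work on the single torus $\bbr^2/\Lambda_r^*$. Put $P=P_t$ and $P'=a_{t'-t}P_t$, so that $x_{t'}(\alpha,\beta)=P'(0,e^r\beta)$. The element $c_{r'-r}$ normalizes $W$ and maps $Wy_r$ onto $Wy_{r'}$. Hence $P'$ maps Haar measure to $\sigma_{t'}$. For $j=1,2$ we have
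$$P(\xi+he_j)=v(e^{\rho_j}he_j)P(\xi),\qquad P'(\xi+he_j)=v(e^{\rho'_j}he_j)P'(\xi),$$
where
$$\rho_1=\rho_2=\tfrac32\tau,\qquad\rho_1'=\tfrac32\tau'+(r-r'),\qquad\rho_2'=\tfrac32\tau'-(r-r').$$
So $\phi\circ P$, $\phi'\circ P'$ and their product have $C^4$-norm $O(e^{6\eta r+4\theta r})$. By Lemma~\ref{transfer} with $q'=0$ and $R=e^{r/2}$, the covariance we want differs by $O(e^{-\omega r/4})$ from the covariance of $\phi\circ P$ and $\phi'\circ P'$ for Haar measure on the torus.

We estimate the latter. Since $\tau,\tau'\geq\eta r/4$, both $\sigma_t$ and $\sigma_{t'}$ satisfy the hypothesis of Lemma~\ref{short-average} with $E\ll e^{-\gamma_1\eta r/4}$. Moreover
$$\max_j|\rho_j-\rho_j'|=\tfrac32|\tau-\tau'|+(r-r')\geq|t-t'|>\vare_0r.$$
From here on $P$ and $P'$ play symmetric roles, so we may assume $\rho_j-\rho_j'>\vare_0r$ for some $j$. We may also assume $m(\phi)=0$. Translate $\xi$ by $he^{-\rho_j}e_j$ and average over $h\in[0,H]$. With $A_H$ the average along $v(he_j)$, this gives
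$$\left|\int(\phi\circ P)(\phi'\circ P')\,d\xi\right|\ll\sigma_t(|A_H\phi|)+He^{-\vare_0r}\ll H^{-\gamma/2}+H^{2k}E^{1/2}+He^{-\vare_0r}.$$
Take $H=e^{\vare r}$ with $\vare=\min(\vare_0/2,\gamma_1\eta/(32k))$. The right side is then exponentially small in $r$, and so is $\sigma_t(\phi)$. This proves \eqref{e;double}.
\end{proof}

\section{Proofs of Theorems~\ref{bad-pairs} and~\ref{products}}\label{sec;proofs}

\textbf{The divergence statements.} Theorem~\ref{bad-pairs}(i) and Theorem~\ref{products}(i) follow from Theorems~\ref{fibre-good} and~\ref{product-good} by the next proposition.

\begin{prop}\label{borel-cantelli}
Let $\nu$ be good on $\ccal$. If $\sum\psi(q)(\log q)^{d-1}=\infty$, then $\nu(\wcal^\times(\psi))=1$. If $(1,\ldots,1)\in\ccal$ and $\sum\psi(q)=\infty$, then $\nu(\wcal(\psi))=1$.
\end{prop}

\begin{proof}
We begin with the test functions. For $0<\vare\leq1$ we have $m\{\lambda<\vare\}\asymp\vare^{d+1}$; see~\cite[Section 7]{KM2}. Fix a smooth probability density on $G$ supported where $g$ and $g^{-1}$ have norm at most $2$ as operators for the supremum norm. Let $\phi_\vare$ be its convolution with the indicator function of $\{\lambda<\vare/2\}$. Then $0\leq\phi_\vare\leq1$, and $\phi_\vare$ vanishes outside $\{\lambda<\vare\}$. Since derivatives fall on the fixed density,
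$$m(\phi_\vare)\asymp\vare^{d+1},\qquad S(\phi_\vare)\ll1,\qquad S_2(\phi_\vare)^2\ll\vare^{d+1}.$$

Consider the first assertion. For integers $\ell\geq1$ put $V_\ell=e^\ell\psi(e^\ell)$. By monotonicity, $\sum\ell^{d-1}V_\ell=\infty$. Replacing $\psi(q)$ by $\min(\psi(q),1/q)$ preserves this, so we may assume $V_\ell\leq1$. The sum still diverges when restricted to large $\ell$ with $V_\ell\geq\ell^{-d-1}$, and we use only such $\ell$. Put $\vare_\ell=V_\ell^{1/(d+1)}$.

Fix a closed cone with nonempty interior whose nonzero points are interior to $\ccal$. It contains $\asymp\ell^{d-1}$ integer vectors $n$ with $|n|=\ell$. To each of them associate
$$t=n+\tfrac1d\log(1/\vare_\ell)\,(1,\ldots,1),\qquad f_t=\phi_{\vare_\ell}\circ x_t,\qquad V(t)=V_\ell.$$
Let $\tcal$ be the set of these $t$. Since $t=n+O(\log\ell)$, we have $\tcal\subset\ccal$. Also
$$|t|=\frac d{d+1}\,\ell+\frac1{d+1}\log\frac1{\psi(e^\ell)},$$
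which grows by at least $2/3$ when $\ell$ increases. So distinct pairs $(\ell,n)$ give points at distance at least $2/3$ from each other.

Let $Z_R=\sum f_t$ and $E_R=\sum V(t)$, both sums being over $t\in\tcal$ with $|t|\leq R$. Then $E_R\to\infty$, and \eqref{e;single} gives $\nu(Z_R)\asymp E_R$ for large $R$. By \eqref{e;double} and the separation of $\tcal$,
$$\mathrm{Var}_\nu(Z_R)\ll\sum_{t,t'}e^{-\gamma_0|t-t'|}\big(V(t)+V(t')\big)+\sum_{t,t'}e^{-\kappa\max(|t|,|t'|)}\ll E_R+1.$$
Chebyshev's inequality shows that $\sup_RZ_R=\infty$ almost everywhere.

Thus for $\nu$-almost every $y$ we have $\lambda(x_t(y))<\vare_\ell$ for infinitely many $t\in\tcal$. Each such $t$ gives a nonzero $(p,q)\in\bbz^d\times\bbz$ with
$$|q|<e^\ell,\qquad|p_i+qy_i|<V_\ell^{1/d}e^{-n_i}\quad(1\leq i\leq d).$$
The right sides of the last inequalities are at most $1$, so $q\neq0$. Hence $\prod\|qy_i\|<\psi(e^\ell)\leq\psi(|q|)$. These right sides also tend to zero. So either infinitely many $q$ occur, or $qy=0$ in $\bbt^d$ for some $q\neq0$. In both cases $y\in\wcal^\times(\psi)$.

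For the second assertion, repeat the argument with the single vector $n=\frac\ell d(1,\ldots,1)$ for each $\ell$. Now $\sum V_\ell=\infty$, and the inequalities give $\max\|qy_i\|^d<\psi(|q|)$.
\end{proof}

\textbf{The convergence statements.} These need only a mean square estimate. The argument is in the spirit of~\cite{CYu}, with $\ell^2$ bounds in place of $\ell^1$ bounds. For $0<\eta\leq1$ put $K=\lceil1/(4\eta)\rceil$ and
$$\chi_\eta(y)=3K^{-2}\left(\frac{\sin\pi Ky}{\sin\pi y}\right)^2.$$
This is a trigonometric polynomial of degree at most $1/\eta$ with coefficients $O(\eta)$. It is at least $1$ when $\|y\|\leq\eta$, and $0\leq\chi_\eta(y)\ll\min(1,\eta^2\|y\|^{-2})$.

\begin{lem}\label{variance}
Let $\mu$ be $s$-Frostman and let $s'<s$. Write $\int\chi_\eta(qy)\,d\mu(y)=a+E(q)$, where $a=\int_\bbt\chi_\eta\ll\eta$. Then
$$\sum_{1\leq q\leq2Q}|E(q)|^2\ll_{s'}\eta^{s'}Q^{1-s'}.$$
\end{lem}

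\begin{proof}
For $R\geq1$ we have $\sum_{|n|\leq R}|\hat\mu(n)|^2\ll R\iint\chi_{1/(8R)}(y-y')\,d\mu\,d\mu\ll R^{1-s}$. The Cauchy--Schwarz inequality gives $|E(q)|^2\ll\eta\sum_{0<|j|\leq1/\eta}|\hat\mu(jq)|^2$. By the divisor bound, a nonzero integer of size at most $2Q/\eta$ has $O((Q/\eta)^{s-s'})$ representations as $jq$. So the sum is $\ll\eta(Q/\eta)^{1-s'}$.
\end{proof}

Below, $Q$ runs over large powers of $2$. Convergence and monotonicity imply $\psi(Q)\leq1/Q$.

\begin{proof}[Proof of Theorem~\ref{bad-pairs}(ii)]
The set $\Bad$ is a countable union of sets of the form $\{y:q\|qy\|\geq c\mbox{ for all }q\geq1\}$. After restricting and normalizing, we may assume that $\mu_1$ and $\mu_2$ are carried by one such set. For $y$ in it, the points $qy$ with $0\leq q\leq2Q$ are $c/(2Q)$-separated. Therefore
\begin{equation}\label{e;bohr}
\sum_{1\leq q\leq2Q}\chi_\eta(qy)\ll\sum_{j\geq1}\min\big(1,(Q\eta/j)^2\big)\ll Q\eta.
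\end{equation}

Suppose $Q\leq q<2Q$ and $\|q\alpha\|\|q\beta\|<\psi(q)$. Then $\|q\alpha\|\leq\eta_1$ and $\|q\beta\|\leq\eta_2$, where $\eta_1\in[c/(2Q),1]$ is a power of $2$ and $\eta_2=\min(1,2\psi(Q)/\eta_1)$. There are $O(\log Q)$ choices for $\eta_1$. Fix one, and write $m_i(q)=\int\chi_{\eta_i}(qy)\,d\mu_i=a_i+E_i(q)$. Then
$$m_1m_2\leq a_1m_2+a_2m_1+E_1E_2.$$
Choose $s'\in(2/3,s)$. By \eqref{e;bohr}, Lemma~\ref{variance} and the Cauchy--Schwarz inequality,
$$\sum_{q\leq2Q}m_1(q)m_2(q)\ll Q\eta_1\eta_2+(\eta_1\eta_2)^{s'/2}Q^{1-s'}\ll Q\psi(Q)+Q^{1-3s'/2}.$$
This bound, multiplied by $\log Q$, is summable over $Q$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{products}(ii)]
Choose $s'\in(d/(d+1),s)$ and put $\eta=\psi(Q)^{1/d}\leq Q^{-1/d}$. Then $\eta^{s'}Q^{1-s'}\leq Q^{-\kappa}$ for some $\kappa>0$. Let $E_i$ be given by Lemma~\ref{variance} for $\mu_i$. The set of $y$ having a solution $q\in[Q,2Q)$ has $\nu$-measure at most
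$$\sum_{q\leq2Q}\prod_{i=1}^d(a+E_i(q)).$$
Expand the product. The term without any $E_i$ contributes $O(Q\psi(Q))$. A term with one $E_i$ contributes $O(\eta^{d-1}Q^{1/2}Q^{-\kappa/2})=O(Q^{-\kappa/2})$. Since $E_i\ll1$, a term with two or more contributes $O(Q^{-\kappa})$. All these bounds are summable over $Q$, so $\nu(\wcal(\psi))=0$.

Now let $s<d/(d+1)$, and choose $\tau>1/d$ with $s<1/(1+\tau)$. If the integers $q_j$ increase fast enough, then
$$A=\{y:\|q_jy\|\leq q_j^{-\tau}\mbox{ for all }j\}$$
has Hausdorff dimension $1/(1+\tau)$; see~\cite[Example 4.7]{Fa}. By Frostman's lemma it carries an $s$-Frostman measure. But $A^d\subset\wcal(\psi)$ for the summable function $\psi(q)=2q^{-d\tau}$.
\end{proof}

\textbf{Numbers with bounded partial quotients.} Let $F_N\subset\Bad$ be the set of irrationals whose partial quotients are at most $N$. Let $s_N$ be its Hausdorff dimension and let $\mu_N$ be the normalized $s_N$-dimensional Hausdorff measure on it. As $F_N$ is a conformal repeller, $\mu_N$ is $s_N$-Frostman. One has $s_2=0.531\ldots$ and $s_3=0.705\ldots$; see~\cite{He}. Jordan and Sahlsten~\cite{JS} proved that $\mu_N$ has polynomial decay when $s_N>1/2$, that is, for all $N\geq2$.

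\begin{cor}\label{gallagher-FN}
Let $d=2$ and $N\geq3$. Then
$$(\mu_N\times\mu_N)(\wcal^\times(\psi))=\begin{cases}0&\mbox{if }\sum\psi(q)\log q<\infty,\\1&\mbox{if }\sum\psi(q)\log q=\infty.\end{cases}$$
Moreover, for every $N\geq2$, every $\alpha\in\Bad$ and $\mu_N$-almost every $\beta$,
$$\liminf_{q\to\infty}\ q(\log q)^2(\log\log q)\|q\alpha\|\|q\beta\|=0.$$
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{bad-pairs} and Fubini's theorem, since $s_N\geq s_3>2/3$. For the second, apply Theorem~\ref{bad-pairs}(i) for each $j\geq1$ to a function $\psi$ which equals $1/(jq(\log q)^2\log\log q)$ for large $q$.
\end{proof}

\end{document}
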